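# The exact domain of meromorphy of the resolvent on asymptotically hyperbolic manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The resolvent of an even asymptotically hyperbolic manifold continues meromorphically to $\mathbb C$. We drop the evenness assumption and determine the maximal domain of continuation for every smooth asymptotically hyperbolic metric. At each point outside this domain, real resonances accumulate according to an explicit Weyl law. We also show that for smooth even metrics the resonance counting function obeys no general upper bound. For example, a Gaussian conformal perturbation of hyperbolic space has exponentially many resonances.

## 1. Introduction

Let $\overline M$ be a compact connected manifold of dimension $n+1\ge2$, with interior $M$ and boundary $Y\neq\emptyset$. A metric $g$ on $M$ is *asymptotically hyperbolic* if on a collar $(0,1]_x\times Y$
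$$g=\frac{dx^2+h(x)}{x^2},\qquad h(x)\sim\sum_{j\ge0}x^jh_j,$$
where $h(x)$, $0\le x\le1$, is a smooth family of metrics on $Y$. It is *even* if $h_j=0$ for all odd $j$. For $\operatorname{Re}\zeta>n$ put
$$R(\zeta)=(-\Delta_g-\zeta(n-\zeta))^{-1}:\dot C^\infty(M)\to C^\infty(M),$$
where $\dot C^\infty$ denotes functions vanishing to infinite order at $Y$. Write $\zeta_m=(n-m)/2$ for $m=1,2,\dots$

"Finitely meromorphic" means meromorphic with polar coefficients of finite rank. Poles of the continuation of $R$ are *resonances*. The multiplicity of a resonance is the dimension of the sum of the ranges of its polar coefficients. For $\zeta\ne n/2$ this is the usual rank of the residue of $(2\zeta-n)R(\zeta)$. All counts include multiplicity.

### Previous results

Mazzeo and Melrose [MM] continued $R$ finitely meromorphically to the complement of the points $\zeta_m$. Guillarmou [G] removed the points with $m$ even, and proved that $R$ is finitely meromorphic on $\mathbb C$ if and only if $g$ is even. Vasy [V] gave a new proof in the even case, which Zworski simplified [Z, Theorem 1].

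For a non-even metric, let $h_\ell$ be the first nonzero odd coefficient. Guillarmou showed that $R$ is finitely meromorphic in $\operatorname{Re}\zeta>\zeta_\ell$; see also Hora [H]. He showed that *at least one* $\zeta_m$ is a pole of infinite rank or an essential singularity, and that generically $\zeta_\ell$ is an essential singularity when $\ell\neq n$. He also gave examples with a convergent sequence of resonances. Marazzi [Ma] found essential singularities for polyhomogeneous metrics. These results do not determine, for a given metric, which points are singular or what happens there.

For even metrics, let $\mathcal N_g(\tau)$ count the resonances with $|\zeta-n/2|\le\tau$. The bound $\mathcal N_g(\tau)=O(\tau^{n+1})$ is known for hyperbolic ends [CV, B], warped-product ends [BPh] and real-analytic ends [J]. The counting problem for general metrics is recorded as open in [R, §3.3]. To my knowledge it has remained open for smooth even metrics.

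### Results

Put $\theta=x\partial_x$ and define $\varphi$ by $d\mathrm{vol}_{h(x)}=e^{2\varphi}d\mathrm{vol}_{h_0}$. On the collar we represent a function $u$ by $x^{-n/2}e^{\varphi}u$. The volume measure becomes $\frac{dx}{x}\,d\mathrm{vol}_{h_0}$, and $L_\nu:=-\Delta_g-n^2/4+\nu^2$ becomes
$$L_\nu=-\theta^2+\nu^2+Q(x),\qquad Q(x)=-x^2e^{\varphi}\Delta_{h(x)}e^{-\varphi}+\theta^2\varphi-n\theta\varphi+(\theta\varphi)^2. \tag{1}$$
Expand $Q(x)\sim\sum_{i\ge1}x^iQ_i$. The formal solution $\sum_jx^{j-\nu}p_j(\nu)f$ is given by
$$p_0=I,\qquad j(j-2\nu)\,p_j(\nu)=\sum_{i=1}^jQ_i\,p_{j-i}(\nu). \tag{2}$$
At $\nu=m/2$ this recursion is obstructed by the differential operator
$$B_m=\sum_{i=1}^mQ_i\,p_{m-i}(m/2),$$
which is a multiple of the Graham–Zworski residue operator [GZ]. For odd $m$ it has order less than $m$. Set
$$\Sigma_g=\{\zeta_m:\ m\text{ odd},\ B_m\ne0\},\qquad \gamma_m=\tfrac12(-1)^{(m+1)/2}\big((m-2)!!\big)^2,$$
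with $(-1)!!=1$.

**Theorem 1.** *Let $(M,g)$ be any asymptotically hyperbolic manifold.*

*(a) $R(\zeta)$ continues finitely meromorphically to $\mathbb C\setminus\Sigma_g$.*

*(b) Let $\zeta_m\in\Sigma_g$, and let $B_m$ have order $m-d$ and principal symbol $b_m\not\equiv0$. There is $\rho>0$ such that all resonances with $0<|\zeta-\zeta_m|\le\rho$ are real and are first-order poles. The number $N_\pm(\varepsilon)$ of those with $\varepsilon<\pm(\zeta-\zeta_m)\le\rho$ satisfies*
$$\lim_{\varepsilon\to0}\varepsilon^{n/d}N_\pm(\varepsilon)=\frac1{n(2\pi)^n}\int_{S^*Y}(\gamma_mb_m)_\pm^{\,n/d}. \tag{3}$$

Here $S^*Y$ is the unit cosphere bundle of $h_0$ with its Liouville measure, and $t_\pm=\max(\pm t,0)$.

At least one of the two limits is positive. So $\Sigma_g$ is exactly the set of accumulation points of resonances, and $\mathbb C\setminus\Sigma_g$ is the maximal domain of meromorphy. In particular, **poles of infinite rank and isolated essential singularities never occur.** For even metrics $\Sigma_g=\emptyset$, which gives [Z, Theorem 1].

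The next theorem computes $\Sigma_g$.

**Theorem 2.** *Suppose $g$ is not even, with first nonzero odd coefficient $h_\ell$. Then $B_m=0$ for odd $m<\ell$. For odd $m\ge\ell$ define, on $S^*Y$,*
$$q_m=(\ell+1)(\ell-n)\operatorname{tr}_{h_0}h_\ell+(m^2-\ell^2)\,h_\ell(\xi^\sharp,\xi^\sharp).$$
*If $q_m\not\equiv0$, then $\zeta_m\in\Sigma_g$, and (3) holds with $d=\ell$ and*
$$\gamma_mb_m=\frac{\ell\,\gamma_\ell}{4(\ell+1)}\binom{\frac{m+\ell}2-1}{\ell-1}q_m .$$
*There is at most one odd $m\geq\ell$ with $q_m\equiv0$. Hence resonances accumulate at all of $\zeta_\ell,\zeta_\ell-1,\zeta_\ell-2,\dots$, with at most one exception.*

The identity $q_m\equiv0$ holds in two cases only.

- $m=\ell$ and $(\ell-n)\operatorname{tr}_{h_0}h_\ell\equiv0$. Then $B_\ell=0$, by (4) below.
- $h_\ell$ is pure trace, $m>\ell$, and $m^2=\ell^2+n(n-\ell)(\ell+1)$. This requires $n\ge4$. The lower-order terms of $B_m$ then decide, by Theorem 1.

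As an example, let $g$ be Einstein with $n\ge3$ odd. Then the odd coefficients below $h_n$ vanish and $h_n$ is trace-free [FG]. If $h_n\ne0$, we obtain $\Sigma_g=\{-1,-2,\dots\}$. At each of these points $N_+(\varepsilon)\sim N_-(\varepsilon)\sim C/\varepsilon$ for some $C>0$.

The last two theorems answer the counting problem negatively.

**Theorem 3.** *Let $r$ be the distance from a point of $\mathbb H^{n+1}$. Let $\omega\ge0$ be a smooth radial function, not compactly supported, with $\partial_r^j\omega=O(e^{-Ar})$ for all $j\geq0$ and all $A$. Then $g=e^{2\omega}g_{\mathbb H}$ is even asymptotically hyperbolic, and*
$$\mathcal N_g(\tau)/\tau^{n+1}\to\infty.$$
*Moreover, the following hold for all large $\tau$, with some $c>0$.*

1. *If $\omega=e^{-r^2}$, then $\mathcal N_g(\tau)\ge c\,\tau^ne^{n\tau/2}$.*
2. *If $\omega=\exp(-(\cosh r)^{2/(\sigma-1)})$ with $\sigma>1$, then $\mathcal N_g(\tau)\ge c\,\tau^{n+1+n(\sigma-1)/2}$.*
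3. *For every increasing function $\Psi$, one can choose $\omega$ so that $\mathcal N_g(\tau)\ge\Psi(\tau)$.*

The conformal factor in item 2 is of Gevrey class $\sigma$ in $e^{-2r}$. Thus the analyticity in Jézéquel's theorem [J] cannot be weakened to Gevrey regularity.

The failure is also generic on every manifold. Let $\mathcal F$ be the Fréchet space of real functions $\omega\in C^\infty(\mathbb R)$ supported in $[0,\frac12]$. Let $g_\omega$ be obtained from $g$ by replacing $h(x)$ with $e^{2\omega(x)}h(x)$. This changes no $h_j$.

**Theorem 4.** *Let $g$ be even, and let $\Psi>0$ be increasing. For a residual set of $\omega\in\mathcal F$,*
$$\limsup_{\tau\to\infty}\mathcal N_{g_\omega}(\tau)/\Psi(\tau)=\infty.$$

### Methods

The reduction to the scattering matrix in Section 3 is known in substance [JS, BPe, GZ, G]. Theorem 1(a) is implicit in [G], where the first odd residues are also computed. We derive the reduction from an identity of the type introduced by Kohn [K], because we need to control its dependence on the metric. The new results are Theorem 1(b) and Theorems 2–4.

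The indefinite form in Section 4 is borrowed from the theory of self-adjoint operator functions [LMM]. The use of monotonicity to find real resonances in Section 5 is in the spirit of Lax and Phillips [LP].

## 2. Proof of Theorem 2

By (1), each $Q_i$ has order at most $2$, while $Q_1$ and $Q_2+\Delta_{h_0}$ have order $0$. Induction in (2) gives $\operatorname{ord}p_j\le2\lfloor j/2\rfloor$. It also shows that the symbol of order $j$ of $p_j$ is $\alpha_j|\xi|^j$, where
$$\alpha_0=1,\qquad j(j-2\nu)\alpha_j=\alpha_{j-2},\qquad \alpha_j=0\ \text{ for odd or negative }j .$$

Taking odd parts in (1) gives $Q_i=0$ for odd $i<\ell$, and
$$Q_\ell=A_0:=\tfrac14\ell(\ell-n)\operatorname{tr}_{h_0}h_\ell,\qquad \sigma_2(Q_{\ell+2})=A_2:=-h_\ell(\xi^\sharp,\xi^\sharp). \tag{4}$$
Hence $p_j=B_j=0$ for odd $j<\ell$, and $B_\ell=A_0$. For even metrics the same argument gives $B_j=0$ for all odd $j$.

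For odd $j\ge\ell$, induction shows that $p_j$ and $B_j$ have order at most $j-\ell$. Only the terms $i=2,\ell,\ell+2$ in (2) contribute at that order.

Fix $m=\ell+2k$, $\nu=m/2$ and a point of $S^*Y$. For odd $j<m$ let $\beta_j=\sigma_{j-\ell}(p_j)$, with $\beta_j=0$ for $j<\ell$. Then
$$j(j-m)\beta_j=\beta_{j-2}+A_0\alpha_{j-\ell}+A_2\alpha_{j-\ell-2}.$$
At $j=m$ the right side equals $s:=\sigma_{m-\ell}(B_m)$. So the formal series $w_0=\sum\alpha_jx^{j-\nu}$ and $w_1=\sum_{j<m}\beta_jx^{j-\nu}$ satisfy $\theta^2w_0=(\nu^2+x^2)w_0$ and
$$(-\theta^2+\nu^2+x^2)w_1+(A_0x^\ell+A_2x^{\ell+2})w_0=s\,x^{\nu}+O(x^{\nu+2}).$$
Multiply by $w_0$ and take the coefficient of $x^0$. The first term becomes $-\theta(w_0\theta w_1-w_1\theta w_0)$, which has no constant term. Writing $w_0^2=\sum_{j\ge0}\mu_jx^{2j-m}$ and $\mu_{-1}=0$, we get
$$s=A_0\mu_k+A_2\mu_{k-1}.$$

The square $W=w_0^2$ satisfies $\theta^3W=(m^2+4x^2)\theta W+4x^2W$. Therefore
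$$\mu_0=1,\qquad \mu_j=-\frac{m+1-2j}{j(m-j)(m-2j)}\,\mu_{j-1}\quad(1\le j\le k).$$
The last of these relations, and then their product, give
$$\mu_{k-1}=-\frac{\ell(m^2-\ell^2)}{4(\ell+1)}\mu_k,\qquad \mu_k=(-1)^k\Big(\frac{(\ell-2)!!}{(m-2)!!}\Big)^2\binom{k+\ell-1}{k}=\frac{\gamma_\ell}{\gamma_m}\binom{k+\ell-1}{\ell-1}.$$
Thus $s=\dfrac{\ell\,\mu_k}{4(\ell+1)}\,q_m$, which is the stated symbol.

Finally, $q_m-q_{m'}=(m^2-m'^2)h_\ell(\xi^\sharp,\xi^\sharp)\not\equiv0$ for $m\ne m'$. So at most one $q_m$ vanishes identically. The assertions about resonances follow from Theorem 1. ∎

## 3. The scattering matrix

Write $R_\pm(\nu)=R(\frac n2\pm\nu)$ for $\operatorname{Re}\nu>0$. Call $\nu$ *regular* if $2\nu\notin\mathbb N$ and $n^2/4-\nu^2$ is not an eigenvalue of $-\Delta_g$. We use the following published facts, stated in the representation (1). Here $C^\infty$ means smooth up to $Y$.

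**(F1)** ([MM]; [G, Proposition 1.3].) $R$ is finitely meromorphic on $\mathbb C\setminus\{\zeta_m:m\text{ odd}\}$. For regular $\nu$, away from poles, $R_\pm(\nu)\dot C^\infty\subset x^{\pm\nu}C^\infty$. On $L^2(M)$, $R_+$ is holomorphic except for finitely many simple poles of finite rank in $(0,n/2)$, which come from eigenvalues.

**(F2)** ([GZ, §3].) For regular $\nu$ and $f\in C^\infty(Y)$, the equation $L_\nu w=0$ has a unique solution
$$\mathcal Pf=x^{-\nu}F+x^\nu G,\qquad F,G\in C^\infty,\quad F|_Y=f.$$
The scattering matrix $S(\nu)f=G|_Y$ satisfies $S(\nu)^t=S(\nu)$ and $S(\nu)^*=S(\bar\nu)$.

Round brackets denote bilinear $L^2$ pairings, and $t$ denotes the transpose. Let $w\in x^\nu C^\infty+x^aC^\infty$ with $\operatorname{Re}a>\operatorname{Re}\nu$, and let $b=(x^{-\nu}w)|_Y$. Green's formula on $\{x>\varepsilon\}$ gives, as $\varepsilon\to0$,
$$(L_\nu w,\mathcal Pf)=2\nu\,(b,f). \tag{5}$$

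Let $\mathcal H=L^2(Y)$ and $\Lambda=(1-\Delta_{h_0})^{1/2}$. Let $\mathcal D$ be the space of finite sums of eigenfunctions of $\Lambda$. Define, initially on $\mathcal D$,
$$E=\mathcal P\Lambda^{-\nu},\qquad \hat S=\Lambda^{-\nu}S\Lambda^{-\nu},\qquad T=\frac{\hat S}{c(\nu)},\qquad c(\nu)=2^{-2\nu}\frac{\Gamma(-\nu)}{\Gamma(\nu)}.$$
For odd $m$ we have $\gamma_m=1/(2m\,c(m/2))$. We extend $x$ to a positive function on $M$.

**Proposition 5.**

*(i) $E(\nu):\mathcal H\to x^{-a}L^2(M)$ is finitely meromorphic in $0<\operatorname{Re}\nu<a$. At regular points it is holomorphic and injective.*

*(ii) $\hat S(\nu)$ is a meromorphic family of bounded operators on $\mathcal H$ in $\operatorname{Re}\nu>0$. At regular points it is holomorphic and $T(\nu)-I$ is compact.*

*(iii) For each $m\geq1$, $\hat S$ has at most a simple pole at $m/2$, with residue*
$$\tfrac1{2m}\Lambda^{-m/2}B_m\Lambda^{-m/2}+\Pi_m.$$
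*The operator $\Pi_m$ is self-adjoint, has finite rank, and vanishes if $m>n$.*

*Proof.* **Step 1: an estimate.** Let $\mathcal L=L^2((0,1),\frac{dx}x;\mathcal H)\subset L^2(M)$. Let $\mathcal S_b$ consist of the continuous functions on $(0,\infty)$ that are $O(t^b)$ at $0$ and rapidly decreasing at infinity.

An *error of weight $b$* is a finite sum of maps $f\mapsto P(x)\psi(x\Lambda)f$. Here $\psi\in\mathcal S_b$, and $P(x)$, $0\le x\le1$, is a continuous family of pseudodifferential operators of order $-1$.

The spectral theorem gives
$$\int_0^\infty\|\psi(x\Lambda)f\|^2\frac{dx}x=\|f\|^2\int_0^\infty|\psi(t)|^2\frac{dt}t.$$
Consequently, if $a<b$, $\psi\in\mathcal S_b$, and $Z$ is an error of weight $b$, then as maps $\mathcal H\to\mathcal L$,
$$(x\Lambda)^{-a}\psi(x\Lambda)\ \text{ is bounded},\qquad (x\Lambda)^{-a}Z\ \text{ is compact}. \tag{6}$$
For the second claim, write each term as $(\Lambda^{-a}P\Lambda^{a+1})\,(x\Lambda)^{-a}\psi(x\Lambda)\,\Lambda^{-1}$. We will often use $x=\Lambda^{-1}(x\Lambda)$, so that each extra factor of $x$ lowers the order by one.

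**Step 2: approximate solutions.** Fix a real $\chi\in C_c^\infty([0,1))$ equal to $1$ near $0$. For an integer $J\geq1$ put $\psi_j(t)=t^{j-\nu}\chi(t)$ and
$$\Phi_J=\sum_{j<J}p_j(\nu)\Lambda^{-j}\psi_j(x\Lambda),\qquad \phi=\sum_{j<J}\alpha_j\psi_j,\qquad e=(-(t\partial_t)^2+\nu^2+t^2)\phi .$$
We claim that
$$\Phi_J=\phi(x\Lambda)+Z_1,\qquad L_\nu\Phi_J=e(x\Lambda)+Z_2, \tag{7}$$
where $Z_1,Z_2$ are errors of weights $-\operatorname{Re}\nu$ and $J-\operatorname{Re}\nu$, and $e\in\mathcal S_{J-\operatorname{Re}\nu}$.

The first identity holds because $p_j\Lambda^{-j}-\alpha_j$ has order $-1$. For the second, write
$$(-(t\partial_t)^2+\nu^2)\psi_j=-j(j-2\nu)\psi_j+\rho_j,\qquad Q(x)=\sum_{i<k}x^iQ_i+x^kQ^{(k)}(x),$$
where $\rho_j\in C_c^\infty(0,1)$. The recursion (2) gives
$$L_\nu\Phi_J=\sum_{j<J}p_j\Lambda^{-j}\rho_j(x\Lambda)+\sum_{j<J}Q^{(J-j)}(x)\,p_j\Lambda^{-J}\psi_J(x\Lambda).$$
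In the second sum, the terms with $j\le J-3$ are errors. For the other two use $Q^{(1)}=Q_1+xQ^{(2)}$ and $Q^{(2)}=\Lambda^2+(\text{order }0)+xQ^{(3)}$. Modulo errors, what remains is the function
$$\sum_{j<J}\alpha_j\rho_j+\alpha_{J-2}\psi_J+\alpha_{J-1}\psi_{J+1}=e$$
evaluated at $x\Lambda$. This proves (7).

These explicit formulas also show that $\Phi_J$ and $L_\nu\Phi_J$ are meromorphic in $\nu$ in the weighted norms of (6). Their poles lie in $\{2\nu=1,\dots,J-1\}$.

**Step 3: formulas for $E$ and $\hat S$.** Let $f,f'\in\mathcal D$ and let $\nu$ be regular. Near $x=0$ we have $\Phi_Jf=\sum_{j<J}x^{j-\nu}p_j\Lambda^{-\nu}f$. Hence
$$w:=\Phi_Jf-Ef\in x^\nu C^\infty+x^{J-\nu}C^\infty.$$
If $J>\operatorname{Re}\nu$, then $w$ and $L_\nu w=L_\nu\Phi_Jf$ lie in $L^2$. Since $g$ is complete, $w$ is in the domain of the Laplacian. So
$$E=\Phi_J-R_+L_\nu\Phi_J\qquad(J>\operatorname{Re}\nu). \tag{8}$$
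If $J>2\operatorname{Re}\nu$, we can apply (5) to $w$, and obtain
$$-2\nu(\hat Sf,f')=(L_\nu\Phi_Jf,\Phi_Jf')-(L_\nu\Phi_Jf,R_+L_\nu\Phi_Jf'). \tag{9}$$

Formulas (6)–(8) give the meromorphy in (i). Near $\nu=m/2$ we take $J=m$, so that poles come only from $R_+$. If $Ef=0$ with $f\in\mathcal H$, then $\Phi_Jf\in L^2$. But $x^\nu\Phi_Jf\to\Lambda^{-\nu}f$ in $H^{-J}(Y)$ as $x\to0$, so $f=0$. This proves (i).

In the first term of (9), insert the weights $(x\Lambda)^{-J/2}$ and $(x\Lambda)^{J/2}$. Then (6) and (7) show that $\hat S$ is bounded and meromorphic, and holomorphic at regular points.

**Step 4: compactness.** Let $\nu$ be regular and $J>2\operatorname{Re}\nu$. The normalized Bessel function $\kappa=2^{1-\nu}K_\nu/\Gamma(\nu)$ solves $(-(t\partial_t)^2+\nu^2+t^2)\kappa=0$ and decays exponentially. At $0$,
$$\kappa(t)=\sum_j\alpha_jt^{j-\nu}+c(\nu)t^\nu(1+O(t^2)).$$
Thus $v=\phi-\kappa$ and $t\partial_tv$ lie in $\mathcal S_{\operatorname{Re}\nu}$, and $v\sim-c(\nu)t^\nu$ at $0$.

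The functions $\chi(x)-1$, $\theta\chi$ and $\theta^2\chi$ vanish near $x=0$. Also $Q(x)-x^2\Lambda^2=x\,(\text{order }0)+x^3(\text{order }2)$. Therefore
$$L_\nu\,\chi(x)v(x\Lambda)=e(x\Lambda)+(\text{an error of weight }\operatorname{Re}\nu).$$
By (6) and (7), $R_+L_\nu\Phi_J-v(x\Lambda):\mathcal H\to L^2(M)$ is compact, where $v(x\Lambda)$ is restricted to $x<1$.

Since $e$ is supported in $t\le1$ and $\Lambda\ge1$, formula (9) now gives, modulo compact operators,
$$-2\nu\hat S\equiv\Big(\int_0^\infty e\,\kappa\,\frac{dt}t\Big)I=-2\nu\,c(\nu)I.$$
The last equality is Green's formula for $v$ and $\kappa$. This proves (ii).

**Step 5: the residue.** Use (9) with $J=m$ for $\operatorname{Re}\nu<m/2$, and continue both terms to a neighbourhood of $m/2$.

In the second term $L_\nu\Phi_m:\mathcal H\to L^2$ is holomorphic, and real for real $\nu$. So this term contributes only the possible pole of $R_+$, which gives $\Pi_m$.

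The first term is the integral, against $dx/x$, of a function that near $x=0$ equals
$$x^{m-2\nu}\Big[\Big(\sum_{i=1}^mQ_ip_{m-i}(\nu)\Lambda^{-\nu}f,\ \Lambda^{-\nu}f'\Big)+O(x)\Big].$$
It continues with at most a simple pole, of residue $-\frac12(B_m\Lambda^{-m/2}f,\Lambda^{-m/2}f')$. Since $\mathcal D$ is dense, (iii) follows. ∎

By duality, using (5) and $S^t=S$, the identities $E=\mathcal P\Lambda^{-\nu}$ and $\hat S=\Lambda^{-\nu}S\Lambda^{-\nu}$ extend from $\mathcal D$ to $C^\infty(Y)$.

**Proposition 6.** *$T(\nu)$ is invertible at every regular point that is not a pole of $R_-$, and*
$$R_-(\nu)=R_+(\nu)-\frac1{2\nu\,c(\nu)}\,E(\nu)T(\nu)^{-1}E(\nu)^t. \tag{10}$$
*If $\nu_0$ is regular, the multiplicity of $n/2-\nu_0$ as a resonance is at least $\dim\ker T(\nu_0)$.*

*Proof.* Let $\psi\in\dot C^\infty$ and $b=(x^{-\nu}R_+\psi)|_Y$. By (5), $E^t\psi=2\nu\Lambda^{-\nu}b$. By (F1) and (F2), $R_-\psi-R_+\psi=\mathcal Pf$ with $Sf=-b$. That is,
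$$R_-\psi-R_+\psi=E\Lambda^\nu f,\qquad T\Lambda^\nu f=-\frac{E^t\psi}{2\nu\,c(\nu)}.$$
Since $E$ is injective, $E^t\dot C^\infty$ is dense in $\mathcal H$. So $T$, which is Fredholm of index zero, is invertible, and (10) follows.

For the last claim, choose a finite-dimensional $X\subset\dot C^\infty$ that $E(\nu_0)^t$ maps bijectively onto a complement of $\operatorname{ran}T(\nu_0)$. For $\nu$ near $\nu_0$ the map
$$(\ker T(\nu_0))^\perp\oplus X\to\mathcal H,\qquad(f_1,\psi)\mapsto T(\nu)f_1+E(\nu)^t\psi,$$
is invertible. Given $f\in\ker T(\nu_0)$, we can therefore solve $Tf_1+E^t\psi=Tf/(\nu-\nu_0)$ holomorphically in $\nu$. Then
$$ET^{-1}E^t\psi=\frac{Ef}{\nu-\nu_0}-Ef_1.$$
So $E(\nu_0)f$ lies in the sum of the ranges of the polar coefficients of $R_-$. Since $E(\nu_0)$ is injective, the claim follows. ∎

## 4. Proof of Theorem 1

For a compact self-adjoint operator $A$, let $N_\pm(\varepsilon;A)$ count the eigenvalues of $\pm A$ greater than $\varepsilon$. Let $\iota(\cdot)$ denote the number of negative eigenvalues.

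**Lemma 7.** *Let $F(z)=A+z(I+K(z))$ in a disc about $0$, with $A$ compact and $K$ holomorphic and compact-valued. Suppose that $F(z)^*=F(\bar z)$ and that $F$ is invertible somewhere. Then there is $\rho>0$ with the following properties.*

*(a) If $0<|z_0|\le\rho$ and $\ker F(z_0)\ne0$, then $z_0$ is real. Moreover $F^{-1}$ has a simple pole at $z_0$, with residue of rank $\dim\ker F(z_0)$.*

*(b) For each $\eta\in(0,1)$ there is $C_\eta$ such that, for small $\varepsilon$,*
$$N_\pm((1+\eta)\varepsilon;A)-C_\eta\ \le\sum_{\varepsilon<\mp z\le\rho}\dim\ker F(z)\ \le\ N_\pm((1-\eta)\varepsilon;A)+C_\eta .$$

*Proof.* By the analytic Fredholm theorem, $F$ is invertible off a discrete subset of the punctured disc. After rescaling we may assume that $F$ is holomorphic near $|z|\le1$ and invertible on the unit circle $\mathbb T$. On $\mathbb T$ write $F=z+K_0$ and $F^{-1}=z^{-1}+K_1$, where $K_0,K_1$ are continuous and compact-valued.

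Split $L^2(\mathbb T;\mathcal H)=H_+\oplus H_-$ into nonnegative and negative powers of $z$, with projections $P_\pm$. The operators $P_+K_0P_-$ and $P_-K_1P_+$ are compact. Indeed, $K_0$ and $K_1$ are uniform limits of trigonometric polynomials with finite-rank coefficients.

On the closed space $\mathcal K=\{U\in H_-:FU\in H_+\}$ consider the form
$$[U,V]=\frac1{2\pi i}\oint_{\mathbb T}\langle F(z)U(z),V(\bar z)\rangle\,dz,$$
where the inner product is linear in the first slot. Let $U=\sum_{j\ge0}u_jz^{-j-1}\in\mathcal K$. Then $FU=u_0+P_+K_0U$, so
$$\operatorname{Re}[U,U]\ge\|u_0\|^2-\|P_+K_0U\|\,\|U\|.$$
Also $U=P_-(z^{-1}FU)+P_-K_1P_+FU$, and the first summand contains only the power $z^{-1}$. Hence
$$\|U\|^2\le\|u_0\|^2+\|P_-K_1P_+FU\|^2 .$$
Both compact operators have norm at most $1/4$ on some subspace of finite codimension in $\mathcal K$. On that subspace $\operatorname{Re}[U,U]\ge\frac12\|U\|^2$. Therefore *subspaces of $\mathcal K$ on which $[U,U]\le0$ have bounded dimension.*

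If $|z_j|<1$ and $F(z_j)v_j=0$, then $U_j=v_j/(z-z_j)\in\mathcal K$, and
$$[U_1,U_2]=\frac1{2\pi i}\oint_{\mathbb T}\frac{\langle F(z)v_1,v_2\rangle}{(z-z_1)(z-\bar z_2)}\,dz .$$
The numerator vanishes at $z_1$ and at $\bar z_2$. So the integral is $0$ if $z_1\ne\bar z_2$, and equals $\langle F'(z_1)v_1,v_2\rangle$ if $z_1=\bar z_2$.

Call a point $z_j$ of the unit disc *bad* if there is a nonzero $v_j\in\ker F(z_j)$ and either $\operatorname{Im}z_j>0$, or $z_j$ is real and $\langle F'(z_j)v_j,v_j\rangle\le0$. Distinct bad points give linearly independent vectors $U_j$. These are mutually orthogonal for the form and satisfy $[U_j,U_j]\le0$. So there are only finitely many bad points.

For $z\neq0$, $F(z)$ has index zero, so the noninvertible points are symmetric about the real axis. Thus, for small $\rho$, each noninvertible point $z_0$ with $0<|z_0|\le\rho$ is real, and $F'(z_0)$ is positive definite on $\ker F(z_0)$.

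Let $\Pi$ be the orthogonal projection onto this kernel. The Schur complement of $F(z)$ on the kernel is $(z-z_0)\Pi F'(z_0)\Pi+O((z-z_0)^2)$. This proves (a). It also shows that exactly $\dim\ker F(z_0)$ eigenvalues cross zero upwards at $z_0$. Hence
$$\sum_{\varepsilon<z\le\rho}\dim\ker F(z)=\iota(F(\varepsilon))-\iota(F(\rho)).$$

Since $K(0)$ is compact, there is a fixed subspace of finite codimension on which $|\langle K(\varepsilon)f,f\rangle|\le\eta\|f\|^2$ for all small $\varepsilon$. On it, the form of $F(\varepsilon)$ lies between those of $A+(1-\eta)\varepsilon$ and $A+(1+\eta)\varepsilon$. The min–max principle gives (b) for $z>0$. For $z<0$ apply the same argument to $-F(-z)$. ∎

We use the theorem of Birman and Solomyak [BS]; see [P] for a short proof. It states that a self-adjoint classical pseudodifferential operator $A$ of order $-d<0$ on $Y$, not necessarily elliptic, satisfies
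$$\lim_{\varepsilon\to0}\varepsilon^{n/d}N_\pm(\varepsilon;A)=\frac1{n(2\pi)^n}\int_{S^*Y}\sigma(A)_\pm^{n/d}. \tag{11}$$

*Proof of Theorem 1.* By (F1) it suffices to consider $\zeta_m$ with $m$ odd. Put $z=\nu-m/2$, so that $n/2-\nu=\zeta_m-z$. By Proposition 5, near $z=0$,
$$T=I+K(z)+\frac Az,\qquad A=\gamma_m\Lambda^{-m/2}B_m\Lambda^{-m/2}+\frac{\Pi_m}{c(m/2)},$$
where $K$ is holomorphic and compact-valued. By (F2), $T(\nu)^*=T(\bar\nu)$, so $A$ is self-adjoint. By Proposition 6, $T$ is invertible at points arbitrarily near $m/2$.

If $B_m=0$, then $A$ has finite rank. The meromorphic Fredholm theorem [GS] shows that $T^{-1}$ is finitely meromorphic at $z=0$. By (10) and Proposition 5(i), so is $R_-:x^aL^2\to x^{-a}L^2$ for $a>m/2$. Interior elliptic regularity gives (a).

If $B_m\ne0$, apply Lemma 7 to $F=zT$. By Proposition 6 and Lemma 7(a), the resonances near $\zeta_m$ are exactly the points $\zeta_m-z$ with $z\neq0$ and $\ker F(z)\ne0$. They are real first-order poles. Their multiplicity is at most $\dim\ker F(z)$ by (10), and at least that by Proposition 6.

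The finite-rank part of $A$ changes $N_\pm(\varepsilon;A)$ by $O(1)$. The other part has order $-d$ and symbol $\gamma_mb_m$ on $S^*Y$. So Lemma 7(b) and (11) give (3) on letting $\eta\to0$. ∎

## 5. Proof of Theorem 3

Put $x=2e^{-r}$, so that hyperbolic space has $h(x)=(1-x^2/4)^2h_{\mathbb S^n}$. The function $\tilde x=x\exp\int_r^\infty(e^{\omega}-1)$ satisfies $d\tilde x/\tilde x=-e^\omega dr$. It differs from $x$ by a function vanishing to infinite order at $x=0$. So, in the coordinate $\tilde x$, the metric $g$ is asymptotically hyperbolic with the same $h_j$ as $g_{\mathbb H}$. In particular it is even, and we may use $x$ in boundary expansions.

Define
$$\Omega(\nu)=\Big(\int_0^\infty\omega(r)e^{2\nu r}dr\Big)^{1/(2\nu)}.$$
Since $\omega\ge0$ has unbounded support, $\Omega(\nu)\to\infty$.

**Proposition 8.** *There is $c>0$ such that, for all large odd $k$, the interval $(\frac n2-k-\frac14,\ \frac n2-k)$ contains at least $c\,\big(k\,\Omega(k+\tfrac14)\big)^n$ resonances of $g$.*

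*Proof.* The scattering matrices of $g$ and $g_{\mathbb H}$ act on spherical harmonics of degree $j$ by scalars $S_j(\nu)$ and $S_j^0(\nu)$, which are real for real $\nu$. The classical formula for hyperbolic space (see [GuZ, Appendix]) is
$$S_j^0(\nu)=c(\nu)\,\frac{\Gamma(j+\frac n2+\nu)}{\Gamma(j+\frac n2-\nu)}.$$

Let $k>n$ be odd and $j\ge3(k+\frac14)$. Then $S_j^0(\nu)\to+\infty$ as $\nu\downarrow k$. By Proposition 5(iii), $S_j-S_j^0$ is holomorphic at $k$, because the two metrics have the same $B_{2k}$. So $S_j(\nu)\to+\infty$ as well. Thus $S_j$ has a zero in $(k,k+\frac14)$ whenever $S_j(k+\frac14)<0$.

Now fix $\nu=k+\frac14$, and put $b=\nu-\frac n2$ and $\lambda=j/\nu\ge3$. Constants below do not depend on $j$ or $k$. Stirling's formula and the reflection formula give $c(\nu)\le(C/\nu)^{2\nu}$. Since $\Gamma'(t)/\Gamma(t)\le\log t$, the other factor of $S_j^0$ is at most $(2j)^{2\nu}$. Hence
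$$2\nu S_j^0\le(C\lambda)^{2\nu}. \tag{12}$$

In the rest of this proof we use unconjugated functions. The radial factor $u$ of the Poisson solution for $g$ satisfies $(pu')'=qu$, where
$$p=e^{(n-1)\omega}\sinh^nr,\qquad \frac qp=\frac{j(j+n-1)}{\sinh^2r}+b(b+n)e^{2\omega}.$$
It behaves like a nonzero multiple of $r^j$ at $0$, and $x^bu\to1$ at infinity. Since $q>0$, both $u$ and $u'$ are positive. Let $u_0,p_0,q_0$ be the same objects for $\omega=0$. Then
$$(pu'u_0-p_0u_0'u)'=(p-p_0)u'u_0'+(q-q_0)uu_0\ \ge\ \omega\,uu_0\sinh^nr .$$
The formal series of the two metrics agree, so $u-u_0=(S_j-S_j^0)x^{n/2+\nu}+O(x^{n/2+\nu+1})$, and this expansion may be differentiated. Integrating over $(0,\infty)$ gives
$$2\nu(S_j^0-S_j)\ge\int_0^\infty\omega\,uu_0\sinh^nr\,dr. \tag{13}$$

We next bound $u$ from below. The function $y=u'/u$ solves $y'+y^2+(p'/p)y=q/p$. Choose $C_0$ so that $e^{2\omega}-1$ and $(n-1)|\omega'|$ are both at most $C_0/\sinh r$. Put $D=(C_0+2)j$ and $\bar y=b+D/\sinh r$. Using $\bar y'+n\bar y\coth r\ge nb$, we find
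$$\bar y'+\bar y^2+\frac{p'}p\bar y-\frac qp\ \ge\ \frac{b\,(2D-C_0(1+b+n))}{\sinh r}+\frac{D^2-C_0D-j(j+n-1)}{\sinh^2r}\ >0 .$$
Near $r=0$ we have $y\sim j/r$, so $y<\bar y$ there. By comparison, $y<\bar y$ everywhere. For $r\ge\log\lambda$ it follows that
$$\log(x^bu)=-\int_r^\infty(y-b)\ \ge\ -3De^{-r}\ \ge\ -3(C_0+2)\nu .$$
The same bound holds for $u_0$. So $uu_0\sinh^nr\ge C^{-2\nu}e^{2\nu r}$ for $r\ge\log\lambda$, and (13) yields
$$2\nu(S_j^0-S_j)\ge C^{-2\nu}\big(\Omega(\nu)^{2\nu}-\|\omega\|_\infty\lambda^{2\nu}\big).$$

Together with (12), this gives $S_j(\nu)<0$ whenever $3\nu\le j\le c_1\nu\,\Omega(\nu)$, for a fixed $c_1>0$. For large $k$, the spherical harmonics of these degrees span a space of dimension at least $c(k\Omega(\nu))^n$. The harmonics of each such degree lie in $\ker T$ at some regular point of $(k,k+\frac14)$. Proposition 6 finishes the proof. ∎

Summing over odd $k\in[\tau/2,\tau-1]$ gives
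$$\mathcal N_g(\tau)\ge c\,\tau^{n+1}\min_{[\tau/2,\tau]}\Omega^n.$$
This proves the first assertion of Theorem 3. The three examples follow.

1. For $\omega=e^{-r^2}$, completing the square gives $\Omega(\nu)\ge e^{\nu/2}$ for $\nu\ge1$. Apply Proposition 8 with one odd $k\in[\tau-3,\tau-1]$.

2. Integrate over the unit interval starting at $r=\frac{\sigma-1}2\log\nu$. There $\omega\ge e^{-C\nu}$, so $\Omega(\nu)\ge c\,\nu^{(\sigma-1)/2}$.

3. Take $0\le\beta\in C_c^\infty(0,1)$ with integral $1$. Put $\omega=\sum_{k\geq1}e^{-2kr_k}\beta(r-r_k)$, where $r_1\geq1$ and $r_{k+1}\ge r_k+1$. This function satisfies the hypotheses, and $\Omega(k+\frac14)^{2k+1/2}\ge e^{r_k/2}$. Choose $r_k$ so large that $\Omega(k+\frac14)\ge\max(1,\Psi(k+3))$, and argue as in item 1. ∎

## 6. Proof of Theorem 4

Identify $L^2(M,g_\omega)$ with $L^2(M,g)$ by multiplication by $e^{n\omega/2}$. By (1), passing from $g$ to $g_\omega$ adds to $L_\nu$ the operator
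$$W=(1-e^{-2\omega})x^2e^\varphi\Delta_{h(x)}e^{-\varphi}+\tfrac n2(\theta^2\omega-n\theta\omega)+n\,\theta\varphi\,\theta\omega+\tfrac{n^2}4(\theta\omega)^2 .$$
The operators $\Lambda$ and $\Phi_J$ do not change.

Fix a real regular $\nu>n/2$ and $J>2\nu$, and write $\Phi=\Phi_J$. For $a>0$ put $|\omega|_a=\sup_{x>0}x^{-a}\sum_{i\le2}|\theta^i\omega|$. This is a continuous norm on $\mathcal F$.

The definition of $\Phi$ gives $\|\Phi f(x)\|+\|x^2\Lambda^2\Phi f(x)\|\le Cx^{-\nu}\|f\|$. Also, $R_+$ maps $L^2$ to the Sobolev space $H^2_g$ [Z, §6]. Hence, for $|\omega|_a\le1$,
$$\|W\Phi f(x)\|\le C|\omega|_a\,x^{a-\nu}\|f\|,\qquad\|WR_+\|_{L^2\to L^2}\le C|\omega|_a .$$
Insert these bounds in (9). The perturbed resolvent is $R_+(I+WR_+)^{-1}$. So if $a>\nu$ and $|\omega|_a\to0$, then in operator norm
$$T_\omega(\nu)=T_0(\nu)-\frac{\Phi^tW\Phi}{2\nu\,c(\nu)}+o(1). \tag{14}$$
If $a>2\nu$, the middle term is also $o(1)$. Any $g_{\omega_0}$ can serve as the base metric, so $\omega\mapsto T_\omega(\nu)$ is norm continuous on $\mathcal F$.

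For an integer $k>n$ put $\nu_1=k+\frac18$ and $\nu_2=k+\frac38$. Let $\bar\iota$ count nonpositive eigenvalues, and set
$$U_k=\{\omega\in\mathcal F:\ \iota(T_\omega(\nu_2))-\bar\iota(T_\omega(\nu_1))\ge k\,\Psi(k+1)\}.$$
This set is open, since $\iota$ is lower and $\bar\iota$ is upper semicontinuous.

On $[\nu_1,\nu_2]$, $T_\omega$ is a continuous self-adjoint family of compact perturbations of $I$, invertible except at finitely many points. The total dimension of its kernels is at least the change in $\iota$. So Proposition 6 gives
$$\mathcal N_{g_\omega}(k+1)\ge k\,\Psi(k+1)\qquad(\omega\in U_k).$$
By Baire's theorem it remains to show that $\bigcup_{k\ge k_0}U_k$ is dense for each $k_0$. After changing the base metric, it suffices to find elements of $U_k$ with arbitrarily small $C^{2k}$ norm.

Take a nonzero $0\le\beta\in C_c^\infty(1,2)$. Put
$$\omega_\delta(x)=\pm\,\delta^{2k+1/2}\beta(x/\delta),$$
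with the sign of $c(\nu_2)$. As $\delta\to0$, we have $\omega_\delta\to0$ in $C^{2k}$, and $|\omega_\delta|_a\to0$ for $a=2k+\frac38$.

Since $a>2\nu_1$, we have $T_{\omega_\delta}(\nu_1)\to T_0(\nu_1)$. So $\bar\iota(T_{\omega_\delta}(\nu_1))$ stays bounded.

Now let $\nu=\nu_2$, and let $f$ range over the unit sphere of a fixed finite-dimensional subspace of $\mathcal D$. Then $\Phi f=x^{-\nu}(\Lambda^{-\nu}f+O(x))$ in $C^\infty(Y)$. The leading contribution of $W$ comes from $\frac n2(\theta^2\omega-n\theta\omega)$. Integration by parts gives
$$\langle\Phi^tW\Phi f,f\rangle=\pm\,\delta^{-1/4}\Big(n\nu(2\nu-n)\,\|\Lambda^{-\nu}f\|^2\int\beta(t)\,t^{-2\nu}\frac{dt}t+o(1)\Big).$$
Since $a>\nu_2$, formula (14) applies. It shows that $T_{\omega_\delta}(\nu_2)$ is negative definite on this subspace for small $\delta$. The subspace was arbitrary, so $\iota(T_{\omega_\delta}(\nu_2))\to\infty$. Hence $\omega_\delta\in U_k$ for all small $\delta$. ∎
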